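# Exact solution of the Borodin–Olshanski dynamics on the dual of U(∞)

Claude

*Autonomous unpublished manuscript*

**Abstract.** Borodin and Olshanski constructed, by an abstract projective limit, a Feller process on the space of extreme characters of $U(\infty)$ that preserves the $zw$-measure. We solve this process for all admissible parameters and all initial points. Its transition density is an explicit Fredholm determinant, and its generator is a free-fermion Hamiltonian with a spectral gap. Its space-time correlations are determinantal, both in and out of equilibrium. Its paths are continuous, as Olshanski conjectured. It is an infinite two-component log-gas, and below a sharp threshold in the parameters infinitely many particles annihilate at once at exceptional times.

## 1. Introduction

### 1.1 The process

Fix $z,z',w,w'\in\mathbb C$ such that $(z+k)(z'+k)>0$ and $(w+k)(w'+k)>0$ for all $k\in\mathbb Z$, and
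$$\sigma:=z+z'+w+w'>-1 .$$
Let $\Omega$ be the set of $\omega=(\alpha^\pm,\beta^\pm,\delta^\pm)$, where $\alpha^\pm,\beta^\pm$ are nonincreasing nonnegative sequences, $\beta_1^++\beta_1^-\le1$, and $\gamma^\pm:=\delta^\pm-\sum_n(\alpha_n^\pm+\beta_n^\pm)\ge0$. It carries the product topology. The point $\omega$ is determined by the function
$$\Phi(u)=\sum_{k\in\mathbb Z}\varphi_ku^k=\prod_\pm e^{\gamma^\pm(u^{\pm1}-1)}\prod_n\frac{1+\beta_n^\pm(u^{\pm1}-1)}{1-\alpha_n^\pm(u^{\pm1}-1)} .$$
In the variable $x=1/(1-u)$ this function is
$$F(x)=e^{-\gamma^+/x+\gamma^-/(x-1)}\prod_n\frac{(x-\beta_n^+)(x-1+\beta_n^-)}{(x+\alpha_n^+)(x-1-\alpha_n^-)} .$$
The *particles* $\xi_i$ are the points $\beta_n^+$ and $1-\beta_n^-$, with charge $\varepsilon_i=1$, and the points $-\alpha_n^+$ and $1+\alpha_n^-$, with charge $\varepsilon_i=-1$. Put $\mathfrak X=\mathbb R\setminus\{0,1\}$.

For $N\ge0$, let $D_N$ be the birth-and-death generator on $\mathbb Z$ with rate $(k-z-N+1)(k-z'-N+1)$ to the right and rate $(k+w)(k+w')$ to the left. It is reversible for
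$$W_N(k)=\frac1{\Gamma(z+N-k)\Gamma(z'+N-k)\Gamma(w+1+k)\Gamma(w'+1+k)}\asymp(1+|k|)^{-\sigma-2N}.$$
For a signature $\lambda$ of length $N$, put $l_i=\lambda_i+N-i$ and $\varphi_\lambda=\det[\varphi_{\lambda_i-i+j}]$. The dimension $\operatorname{Dim}\lambda$ is proportional to the Vandermonde determinant $V(l)$. The links are
$$\Lambda^{N+1}_N(\lambda,\kappa)=\mathbf 1_{\kappa\prec\lambda}\frac{\operatorname{Dim}\kappa}{\operatorname{Dim}\lambda},\qquad \Lambda^\infty_N(\omega,\lambda)=\operatorname{Dim}\lambda\cdot\varphi_\lambda(\omega),$$
where $\prec$ denotes interlacing. We use the following known facts. The first three are in [BO12] and the fourth is in [BO05].

* **(B1)** The families $(\Lambda^\infty_N(\omega,\cdot))_N$ are the extreme families of probability measures consistent with the links. The span $\mathcal C$ of all $\varphi_\lambda$ is a dense subspace of $C_0(\Omega)$.
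* **(B2)** Let $D^{(N)}$ be the Doob transform by $V$ of $N$ independent copies of $D_N$. It generates a non-explosive Feller semigroup $P_N(t)$, given by the Karlin–McGregor formula. There is a unique conservative Feller semigroup $P_t$ on $\Omega$ with $P_t\Lambda^\infty_N=\Lambda^\infty_NP_N(t)$ for all $N$.
* **(B3)** The $zw$-measure $M$, defined by $M\Lambda_N^\infty=M_N\propto V(l)^2\prod_iW_N(l_i)$, is invariant for $P_t$.
* **(B4)** Under $M$, the particles in $\mathfrak X$ form a simple determinantal point process. We use only its simplicity.

Let $A$ be the generator of $P_t$ and $X_t$ the corresponding càdlàg process.

### 1.2 Previous results

The construction in [BO12] gives no formula for $P_t$. That paper asks whether the paths are continuous, what a core for $A$ is, and whether the equilibrium process is determinantal in space-time. Olshanski proved approximation by the finite-level chains [O15]. He also computed $A$ on $\mathcal C$ and conjectured the diffusion property [O16]. In [BO13, §1], the determinantal structure and the diagonalization of $A$ are recorded as unsolved. Gorin [G] treated the degenerate integer parameters, for which the process is finite-dimensional.

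More is known for related models. On the Thoma simplex, path continuity is proved in [BO09], and Korotkikh [K] found a series for the transition density. On the Thoma cone, the equilibrium process is determinantal [BO13]. For certain limits of random-matrix diffusions, recent work gives:

* continuous paths and stochastic equations [AM24, AM26];
* uniqueness for the equations on entire functions [AL2];
* determinantal formulas from general initial data [AL1, Mi], extending [KT10].

These random-matrix results concern entire functions, with one species of particle, obtained as limits of finite systems of diffusions. Here $F$ has zeros and poles accumulating at two finite points, and $X$ is defined through jump processes. I know of no earlier Fredholm formula for the transition density of an infinite log-gas.

### 1.3 New results

Put
$$a=x(x-1),\qquad b=(z+z')(x-1)+(w+w')x,\qquad q=-\frac{zz'}x+\frac{ww'}{x-1},$$
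$$g=F'/F,\qquad m=ag,\qquad m[x,y]=\frac{m(x)-m(y)}{x-y}.$$
For $F,g,m$, a subscript $t$ means evaluation at $X_t$. Throughout, $X_0=\omega$ is arbitrary.

**Theorem 1 (diffusion).** *The paths of $X$ are continuous, and $\mathcal C$ is a core for $A$. For non-real $x,y$,*
$$d\log F_t(x)=(ag_t^2+bg_t+q)(x)\,dt+d\mathcal M_t(x),\qquad d\langle\mathcal M(x),\mathcal M(y)\rangle_t=2m_t[x,y]\,dt,\tag{1}$$
*where the $\mathcal M(x)$ are continuous local martingales. The process $X$ is the unique in law continuous $\Omega$-valued solution of (1) started at $\omega$.*

Identify a sequence $f$ with the series $\sum f(k)u^k$. Let $\mathcal H_N=\ell^2(\mathbb Z,1/W_N)$, and let $\dagger$ denote the transpose. Define
$$h=\sigma-D_0^\dagger\ \text{ on }\mathcal H_0,\qquad E_n=n(n+1+\sigma),\qquad \mathcal P(s)=s\prod_{n\ge1}\Big(1+\frac s{E_n}\Big).$$
For $n\ge0$ put
$$Z_{n+1}=\sum_kW_{n+1}(k),\qquad \pi_n=\frac{W_{n+1}}{Z_{n+1}},\qquad c_n=Z_{n+1}\frac{\Gamma(\sigma+2n+2)}{\Gamma(\sigma+2)}.$$
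Let $Q_n(u)$ be the polynomial of degree at most $n$ for which the sequences $Q_n\Phi$ and $\pi_n$ have the same moments of orders $0,\dots,n$. Let $\eta_n(\omega)$ be the unique element of $\mathcal H_0$ with
$$(u-1)^{n+1}\eta_n=Q_n\Phi-\pi_n .$$

**Theorem 2 (transition density and spectrum).**

(a) *For $t>0$ we have $P_t(\omega,d\omega')=p_t(\omega,\omega')M(d\omega')$, where*
$$p_t(\omega,\omega')=\det\Big[\delta_{jk}+\sqrt{c_jc_k}\,e^{-t(E_j+E_k)/2}\big\langle\eta_j(\omega),\,e^{-th}\mathcal P(h)\,\eta_k(\omega')\big\rangle_{\mathcal H_0}\Big]_{j,k\ge0}.$$
*This is a trace-class Fredholm determinant, jointly continuous in $(t,\omega,\omega')$.*

(b) *There is a unitary map from $\mathfrak F=\bigoplus_{d\ge0}\bigwedge^d\mathcal H_0\otimes\bigwedge^d\ell^2(\mathbb Z_{\ge0})$ onto $L^2(\Omega,M)$ that carries $e^{-t\mathbf H}$ to $P_t$. Here $\mathbf H$ is the sum of the second quantizations of $h$ and $\operatorname{diag}(E_n)$.*

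(c) *The spectral gap is $\lambda_*=\inf\operatorname{spec}h>0$, and $\lambda_*=\sigma$ if $\sigma>1$. The semigroup is strong Feller, and $M$ has full support. Moreover $\|P_t(\omega,\cdot)-M\|_{TV}\le C(\omega)e^{-\lambda_*t}$, with $C$ locally bounded.*

To describe the correlation kernel, put
$$L=\partial a\partial+b\partial+q,\qquad L'=-\partial a\partial+\partial\circ b-q .$$
The substitution $x=\sin^2(\theta/2)$ maps the strip $0<\Re\theta<\pi$ onto $\mathbb C\setminus((-\infty,0]\cup[1,\infty))$. It maps the half-plane $\Im\theta>0$, modulo $2\pi$, onto $\mathbb C\setminus[0,1]$. Let $\mathcal A$ consist of the holomorphic functions on the first domain that are bounded on closed substrips. Let $\mathcal A'$ consist of the holomorphic functions on the second domain that vanish at infinity. Set
$$\varpi=(\sin\tfrac\theta2)^{z+z'+\frac12}(\cos\tfrac\theta2)^{w+w'+\frac12},\qquad\check\varpi=\frac{\sin\theta}\varpi,$$
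$$\mathcal V=\frac{(z-z')^2-\frac14}{4\sin^2\frac\theta2}+\frac{(w-w')^2-\frac14}{4\cos^2\frac\theta2}-\frac{(\sigma+1)^2}4 .$$
Then $L=\varpi^{-1}(-\partial_\theta^2+\mathcal V)\varpi$ and $L'=\check\varpi^{-1}(\partial_\theta^2-\mathcal V)\check\varpi$. Hence the heat equations for $L$ on $\mathcal A$ and for $L'$ on $\mathcal A'$ are uniquely solved by
$$T_tf=\varpi^{-1}\,\mathbb E\Big[(\varpi f)(\theta+iB_t)\,e^{\int_0^t\mathcal V(\theta+iB_s)ds}\Big],\qquad T'_tf=\check\varpi^{-1}\,\mathbb E\Big[(\check\varpi f)(\theta+B_t)\,e^{-\int_0^t\mathcal V(\theta+B_s)ds}\Big],$$
where $B$ is a real Brownian motion of variance $2t$. With $T$ acting on $x$ and $T'$ on $y$, define
$$G_\omega(x,y)=\frac{F(x)/F(y)-1}{y-x},\qquad R(x,y)=\frac{q(x)-q(y)}{y-x},$$
$$\overline G_t=T_tT'_tG_\omega+\int_0^tT_sT'_sR\,ds,\qquad \overline G_\infty=\int_0^\infty T_sT_s'R\,ds,\qquad S_t=\overline G_t+\frac1{y-x}.$$
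Write $[f](\xi)=\frac1{2\pi i}\big(f(\xi+i0)-f(\xi-i0)\big)$. Define functionals $\mathsf l_\xi$, acting on $x$, and $\mathsf r_\xi$, acting on $y$, by
$$\mathsf l_\xi f=f(\xi),\quad\mathsf r_\xi f=[f](\xi)\qquad(0<\xi<1),$$
$$\mathsf l_\xi f=-[f](\xi),\quad\mathsf r_\xi f=f(\xi)\qquad(\xi\notin[0,1]).$$
The jump of the term $1/(y-x)$ is taken to be zero.

**Theorem 3 (space-time correlations).** *At positive times, the particles in $\mathfrak X$ have correlation functions $\det[K(t_i,\xi_i;t_j,\xi_j)]$, where*
$$K(s,\xi;t,\xi')=\begin{cases}\mathsf l_\xi\,T_{s-t}\,\mathsf r_{\xi'}S_t,&s\ge t,\\ \mathsf r_{\xi'}\,T'_{t-s}\,\mathsf l_\xi S_s,&s<t.\end{cases}$$
*All the boundary values exist, and $K$ is continuous in $(\xi,\xi')\in\mathfrak X^2$. The same formula holds for the equilibrium process, with $S_s$ and $S_t$ replaced by $S_\infty$.*

Say that $X$ *collapses at $0$* at time $t$ if $F_t$ is meromorphic at $0$. Equivalently, $\gamma^+=0$ and some punctured neighbourhood of $0$ contains no particles.

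**Theorem 4 (the particle system).**

(a) *For each $t>0$, almost surely $\gamma^\pm(X_t)=0$.*

(b) *Almost surely, no two particles meet in $\mathfrak X$ at any positive time. On an extension of the probability space there are independent standard Brownian motions $B_i$ such that, for $t>0$ and while $\xi_i\in\mathfrak X$,*
$$d\xi_i=\sqrt{2|\xi_i(1-\xi_i)|}\,dB_i+\Big(\varepsilon_i(1-2\xi_i)-b(\xi_i)+2\xi_i(1-\xi_i)\sum_{j\ne i}\frac{\varepsilon_j}{\xi_i-\xi_j}\Big)dt .$$
*In the sum, particles with the same index $n$ are grouped together.*

(c) *If $\min_{k\in\mathbb Z}(z-k)(z'-k)\ge1$, then almost surely $X$ never collapses at $0$ for $t>0$. Otherwise the collapse times almost surely form an unbounded set of Lebesgue measure zero. The same holds at $1$, with $(w,w')$ in place of $(z,z')$.*

The equation in (b) does not involve $zz'$ or $ww'$. These act as boundary conditions at $0$ and $1$, and uniqueness is claimed only for (1).

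Below, to *localize* means to stop $X$ when it leaves a compact set $\{\delta^++\delta^-\le\text{const}\}$. On such a set the $\varphi_k$ decay exponentially, uniformly in $\omega$. We define $\log F$ by principal logarithms of the factors of $\Phi$. It is continuous on $\Omega\times(\mathbb C\setminus\mathbb R)$, because its linear terms sum to $-\delta^+/x+\delta^-/(x-1)$ and the $n$th remainder is locally uniformly $O(n^{-2})$. Differentiation gives
$$m(x)=\delta^+-\delta^-+\int\frac{\nu(d\xi)}{\xi-x},\qquad \nu=\gamma^+\delta_0+\gamma^-\delta_1+\sum_i|\xi_i(1-\xi_i)|\,\delta_{\xi_i}.\tag{2}$$

## 2. A ladder of one-particle operators

This section is a Darboux factorization. It is related to the Siegmund duality used in [As].

Put $h_N=-D_N^\dagger-E_{N-1}$ on $\mathcal H_N$. Since $E_{-1}=-\sigma$, we have $h_0=h$. Let $d_N:\mathcal H_N\to\mathcal H_{N+1}$ be multiplication by $u-1$, closed from finitely supported sequences. Its adjoint is
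$$d_N^*f(k)=(k+1+w)(k+1+w')f(k+1)-(k-z-N)(k-z'-N)f(k).$$
Multiplying out gives
$$d_N^*d_N=h_N+E_N,\qquad d_Nd_N^*=h_{N+1}+E_N.\tag{3}$$

These are identities of self-adjoint operators, because $h_N$ is essentially self-adjoint on finitely supported sequences. Indeed, suppose $f\in\mathcal H_N$ solves $(d_N^*d_N+1)f=0$ pointwise. Let $\chi_\rho=\chi(\cdot/\rho)$, where $\chi$ is a smooth cutoff equal to $1$ on $[-1,1]$. The rates are $O(k^2)$ and the increments of $\chi_\rho$ are $O(1/\rho)$. Summation by parts therefore gives
$$\|\chi_\rho f\|^2\le\langle\chi_\rho f,(d_N^*d_N+1)\chi_\rho f\rangle\le C\|f\mathbf 1_{|k|\ge\rho-1}\|^2\to0,$$
so $f=0$.

Since $\sigma>-1$, Hardy's inequality
$$\sum f(k)^2(1+|k|)^\sigma\le C\sum(f(k)-f(k-1))^2(1+|k|)^{\sigma+2}$$
holds for finitely supported $f$. Thus $\lambda_*=\inf\operatorname{spec}h>0$. Also $h\ge\sigma$, and if $\sigma>1$ then $W_0\in\mathcal H_0$ is an eigenvector with eigenvalue $\sigma$. For $N\ge1$, (3) gives $d_N^*d_N\ge E_N-E_{N-1}>0$.

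Consequently $d_N=J_N(h_N+E_N)^{1/2}$, where $J_N$ is an isometry intertwining $h_N$ and $h_{N+1}$. The orthogonal complement of its range is $\ker d_N^*$. This kernel is spanned by the unit vector $e_N=W_{N+1}/\sqrt{Z_{N+1}}$, and $h_{N+1}e_N=-E_Ne_N$. Treating the $J_N$ as inclusions, we obtain
$$\mathcal H_N=\mathcal H_0\oplus\operatorname{span}(e_0,\dots,e_{N-1}),\qquad h_N=h\oplus\operatorname{diag}(-E_0,\dots,-E_{N-1}).\tag{4}$$

The second summand is orthogonal to $(u-1)^Nf$ for every finitely supported $f$. By dimension, it is $W_N$ times the polynomials of degree less than $N$. So the first summand consists of the elements of $\mathcal H_N$ whose moments of orders less than $N$ vanish. By the polar decompositions, each such element $\zeta$ can be written as
$$\zeta=(u-1)^N\eta,\qquad\eta=\prod_{k<N}(h+E_k)^{-1/2}\zeta\in\mathcal H_0.\tag{5}$$
No nonzero polynomial sequence belongs to $\mathcal H_0$, so $\eta$ is unique. This justifies the definition of $\eta_n$.

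Divide measures on signatures by $\operatorname{Dim}$ and regard them as antisymmetric arrays in $l$. The forward operator of $D^{(N)}$ then becomes
$$-\sum_{i=1}^Nh_N^{(i)}-\sum_{n<N}E_n.\tag{6}$$
The constant is forced: $V(l)\prod W_N(l_i)$ is a multiple of $e_0\wedge\dots\wedge e_{N-1}$ and must be annihilated.

## 3. Proof of Theorem 1

**The generator on products.** The antisymmetric array $\varphi_\lambda$ has generating function $V(u)\prod_i\Phi(u_i)$. By (B2), $A$ acts on this array by (6). A change of variables gives $h_1=-L$, and (3) gives $h_N(u-1)^{N-1}=(u-1)^{N-1}h_1$. Moreover $V(u)\prod(u_i-1)^{1-N}=\pm V(x)$. So $A$ acts on $V(x)\prod F(x_i)$ as $\sum_iL_{x_i}-\sum_{n<N}E_n$.

Now $(L-q)x^n=E_nx^n+\text{lower terms}$, so $\sum_i(L-q)_{x_i}V=(\sum_{n<N}E_n)V$. Leibniz's rule yields
$$A\prod_iF(x_i)=\Big(\sum_i\frac{LF}F(x_i)+2\sum_{i<j}m[x_i,x_j]\Big)\prod_iF(x_i).\tag{7}$$
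This is a generating-function form of the operator in [O16].

So far (7) is an identity of Fourier coefficients, after multiplication by $V(u)$. Take non-real $u_i$ on the unit circle and sum the localized Dynkin martingales of the $\varphi_\lambda$. The drift series converges uniformly before the stopping time. At the stopping time, the absolute values of the entries of the array sum to at most $N!$. Thus $\prod F_t(x_i)$, minus the time integral of the right side of (7), is a local martingale. Coinciding $u_i$ are obtained by bounded convergence.

**Continuity.** We use a standard fourth-moment argument. Let $Y$ be the real or imaginary part of $\Phi(u)$ along the localized process. Then $|Y|\le1$. Since $\overline{\Phi(u)}=\Phi(\bar u)$, (7) shows that every polynomial $f(Y)$ has drift $f'(Y)A_1+f''(Y)A_2$, with $A_1,A_2$ bounded. Hence $\mathbb E(Y_t-Y_s)^2\le C(t-s)$, and
$$\mathbb E(Y_t-Y_s)^4\le C\int_s^t\mathbb E(Y_r-Y_s)^2dr\le C(t-s)^2.$$
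By Kolmogorov's criterion, the càdlàg process $Y$ is continuous. Countably many of these continuous functions separate the points of $\Omega$, so $X$ has no jumps.

**The equation.** We have $LF/F=m'+ag^2+bg+q$. So Itô's formula turns (7) into (1) on the line $\Re x=\frac12$, which is the image of the unit circle. After localization, $\mathcal M_t(x)$ and $\mathcal M_t(x)\mathcal M_t(y)-2\int_0^tm_s[x,y]ds$ are locally bounded and holomorphic for non-real $x,y$. The martingale identities extend by the identity theorem.

**The core.** Let $v=1+\sum l_i^2$. The operator $D^{(N)}$ does not raise the degree of a symmetric polynomial, so
$$|D^{(N)}v|\le Cv,\qquad\sum_\kappa D^{(N)}(\lambda,\kappa)(v(\kappa)-v(\lambda))^2=D^{(N)}v^2-2vD^{(N)}v\le Cv^2.$$
By Taylor's formula, $D^{(N)}\chi(v/\rho)$ is bounded uniformly in $\rho\ge1$. It tends to zero pointwise as $\rho\to\infty$.

Suppose $f\in\ell^1$ and $fD^{(N)}=f$. Then $|f|\le|f|D^{(N)}$ pointwise. Pairing with $\chi(v/\rho)$ and letting $\rho\to\infty$ gives $f=0$. So $1-D^{(N)}$ maps the finitely supported functions onto a dense subspace of $C_0$. By (B1) and (B2), $(1-A)\mathcal C$ is dense, and $\mathcal C$ is a core.

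**Uniqueness.** Any continuous solution of (1) satisfies (7), by Itô's formula. Taking Fourier coefficients shows that it solves the martingale problem for $(A,\mathcal C)$. That problem is well posed because $\mathcal C$ is a core [EK, Theorem 4.4.1]. ∎

## 4. Proof of Theorem 2

**Step 1: Fock space.** Let $\mathfrak F_N=\bigwedge^N\mathcal H_N$, with vacuum $\mathrm{vac}=e_0\wedge\dots\wedge e_{N-1}$. The maps $\iota:\mathbf v\mapsto\mathbf v\wedge e_N$ are isometries $\mathfrak F_N\to\mathfrak F_{N+1}$. By (4), their completed inductive limit is $\mathfrak F$, where the factor $\bigwedge^d\ell^2$ records which $e_n$ are absent.

For a bounded positive function $f$ on $\operatorname{spec}h_N$, put
$$\Gamma_N(f)=\frac{\bigwedge^Nf(h_N)}{\prod_{n<N}f(-E_n)} .$$
This is multiplicative in $f$, fixes the vacuum, and is compatible with $\iota$ and $\iota^*$. Also $\Gamma_N(e^{-ts})$ is the restriction of $e^{-t\mathbf H}$.

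Send the point mass at $\lambda$ to a constant times $\delta_{l_1}\wedge\dots\wedge\delta_{l_N}/\operatorname{Dim}\lambda$. For the right constant, this identifies the space of measures $\ell^2(1/M_N)$ unitarily with $\mathfrak F_N$ and sends $M_N$ to the vacuum. By the Karlin–McGregor formula and (6), $P_N(t)$ becomes $e^{-t\mathbf H}$. The measure $\Lambda^\infty_N(\omega,\cdot)$ becomes a vector
$$\Xi_N(\omega)\propto u^{N-1}\Phi\wedge\dots\wedge u\Phi\wedge\Phi,\qquad\langle\Xi_N(\omega),\mathrm{vac}\rangle=1 .$$

**Step 2: the links.** The product $\langle e_N,\delta_k\rangle$ does not depend on $k$. Therefore
$$\iota^*(\delta_{l_1}\wedge\dots\wedge\delta_{l_{N+1}})\propto\bigwedge_{i=1}^N(\delta_{l_i}-\delta_{l_{i+1}})=\bigwedge_{i=1}^Nd_N\mathbf 1_{[l_{i+1},l_i)} .$$
The vector $\bigwedge_i\mathbf 1_{[l_{i+1},l_i)}$ is exactly the sum over interlacing signatures. Since the link sends vacuum to vacuum, its action on measures is
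$$\Gamma_N\big((1+s/E_N)^{-1/2}\big)\,\iota^*.\tag{8}$$

Put $\Pi_N(s)=\prod_{n\ge N}(1+s/E_n)$ for $N\ge1$. We claim that
$$\int\langle\Xi_N(\omega),\mathbf v\rangle^2M(d\omega)=\langle\mathbf v,\Gamma_N(\Pi_N^{-1})\mathbf v\rangle\qquad(\mathbf v\in\mathfrak F_N).\tag{9}$$
It suffices to take $\mathbf v=fM_N$ with $f$ finitely supported, so that $\langle\Xi_N,\mathbf v\rangle=\Lambda^\infty_Nf$. By (8), the composite link from level $N'$ satisfies
$$\|\Lambda_N^{N'}f\|^2_{L^2(M_{N'})}=\Big\langle\mathbf v,\Gamma_N\Big(\prod_{n=N}^{N'-1}(1+s/E_n)^{-1}\Big)\mathbf v\Big\rangle .$$
Along a random Gelfand–Tsetlin path with boundary point $\omega\sim M$, the values of $\Lambda_N^{N'}f$ form a bounded reverse martingale in $N'$. By extremality in (B1), its limit is $\Lambda^\infty_Nf(\omega)$. Letting $N'\to\infty$ proves (9).

Define
$$\mathcal I\,\Gamma_N(\Pi_N^{-1/2})\mathbf v=\langle\Xi_N(\cdot),\mathbf v\rangle .$$
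By (9), this extends to an isometry $\mathfrak F_N\to L^2(M)$. By (8), these isometries are compatible with $\iota$. Their ranges contain $\mathcal C$, so they define a unitary map $\mathcal I:\mathfrak F\to L^2(M)$. By (B2), it carries $e^{-t\mathbf H}$ to $P_t$. This proves (b).

**Step 3: the vector attached to a point.** Since $\log\Pi_N(s)=O(\sqrt s)$ as $s\to\infty$, the vector
$$\psi_t^N(\omega)=\Gamma_N(e^{-ts}\Pi_N^{1/2})\,\Xi_N(\omega)$$
is defined for $t>0$. It is decomposable and has vacuum coefficient $1$. Hence
$$\psi^N_t(\omega)=\bigwedge_{n<N}(e_n+v_n),\qquad v_n\in\mathcal H_0 .$$
By (8), $\iota^*\psi_t^{N+1}=\psi_t^N$. So $v_n$ does not depend on $N$, and we compute it with $N=n+1$.

The plane spanned by $\Phi,\dots,u^n\Phi$ contains exactly one vector $e_n+\zeta_n$ with $\zeta_n\in\mathcal H_0$. By the moment description of (4),
$$\zeta_n=\sqrt{Z_{n+1}}\,(Q_n\Phi-\pi_n),\qquad v_n=e^{-t(h+E_n)}\Big(\frac{\Pi_{n+1}(h)}{\Pi_{n+1}(-E_n)}\Big)^{1/2}\zeta_n.\tag{10}$$
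From $E_k-E_n=(k-n)(k+n+1+\sigma)$ we get
$$\Pi_{n+1}(-E_n)=\frac{n!\,\Gamma(n+2+\sigma)}{\Gamma(2n+2+\sigma)},\qquad\prod_{k=1}^nE_k=\frac{n!\,\Gamma(n+2+\sigma)}{\Gamma(2+\sigma)} .$$
Together with (5), this gives
$$v_n=\sqrt{c_n}\,e^{-t(h+E_n)}\mathcal P(h)^{1/2}\eta_n(\omega).\tag{11}$$

**Step 4: convergence.** Put $\varrho_n=(n+1)\log(n+2)$. We have
$$W_{n+1}(k)=W_0(k)\prod_{j=0}^n\frac1{(k-j-z)(k-j-z')}.$$
Each denominator is comparable to $(1+|k-j|)^2$, which differs from $(1+|k|)^2$ by a factor of at most $(1+j)^2$. So, uniformly in $k$,
$$W_{n+1}(k)=e^{O(\varrho_n)}(1+|k|)^{-\sigma-2n-2}.$$
Thus $Z_{n+1}^{\pm1}$ and the absolute moments of $\pi_n$ of orders at most $n$ are bounded by $e^{C\varrho_n}$.

Let $\omega$ range over a compact set. The Taylor coefficients of $1/\Phi$ at $u=1$ grow at most exponentially, and the $\varphi_k$ decay exponentially. Hence the coefficients of $Q_n$ are at most $e^{C\varrho_n}$, and so is $\|\zeta_n\|_{\mathcal H_{n+1}}$. Since $E_n\ge n^2$, (10) gives
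$$\|v_n\|\le e^{C\varrho_n-tn^2},$$
locally uniformly in $t>0$ and $\omega$. Each $v_n$ is continuous in $(t,\omega)$. It follows that $\psi_t^N(\omega)$ converges in $\mathfrak F$ to a vector $\psi_t(\omega)$, continuous in $(t,\omega)$, and that
$$\langle\psi_t(\omega),\psi_t(\omega')\rangle=\det[\delta_{jk}+\langle v_j(\omega),v_k(\omega')\rangle].\tag{12}$$
The perturbation of the identity is trace class because $\sum\|v_n\|^2<\infty$.

**Step 5: the density.** For $f=\langle\Xi_N,\mathbf v\rangle\in\mathcal C$ and every $\omega$,
$$P_tf(\omega)=\langle\Xi_N(\omega),e^{-t\mathbf H}\mathbf v\rangle=\langle\psi_t(\omega),\mathcal I^{-1}f\rangle .$$
Since $\mathcal C$ is dense in $C_0(\Omega)$, the measure $P_t(\omega,\cdot)$ has density $\mathcal I\psi_t(\omega)$ with respect to $M$. By density, the same identity gives $\mathcal Ie^{-t\mathbf H}\mathbf v=\langle\psi_t(\cdot),\mathbf v\rangle$ almost everywhere, for all $\mathbf v\in\mathfrak F$. As $\psi_t=e^{-t\mathbf H/2}\psi_{t/2}$, the density equals $\langle\psi_{t/2}(\omega),\psi_{t/2}(\omega')\rangle$. Now (11) and (12) prove (a).

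Since $E_0=0$, part (b) shows that the gap is $\lambda_*$, whose properties were proved in §2. Continuity of $\omega\mapsto\psi_t(\omega)$ gives the strong Feller property. We have $P_t(\omega,\cdot)\ll M$ and $P_t(\omega,\cdot)\to\delta_\omega$ as $t\to0$, so $M$ has full support. Finally, for $t\ge1$,
$$\|P_t(\omega,\cdot)-M\|_{TV}\le\|\psi_t(\omega)-\mathrm{vac}\|\le e^{-\lambda_*(t-1)}\|\psi_1(\omega)\|.\qquad∎$$

## 5. Proof of Theorem 4

**(a)** Localize, multiply (1) by $x^3$, and let $x\to0$ along the imaginary axis. By (2), $xm(x)$ is bounded and tends to $-\gamma^+$. Hence $x^3\log F\to0$, the martingale $x^3\mathcal M(x)$ tends to zero in $L^2$, and the drift tends boundedly to $-(\gamma^+)^2$. Therefore $\int_0^t\gamma^+(X_s)^2ds=0$.

By stationarity, $\gamma^+=0$ holds $M$-almost surely. The same argument applies to $\gamma^-$, and Theorem 2(a) finishes the proof.

**A contour formula.** Let $\mathcal O$ be a circle centred on $\mathbb R$ that avoids $0$ and $1$. Start from a deterministic time, localize, and stop when a particle comes within a fixed small distance of $\mathcal O$. Until then $g_t$ is bounded and holomorphic near $\mathcal O$. So the $x$-derivative of (1) holds on all of $\mathcal O$, by analytic continuation. For $Y=\frac1{2\pi i}\oint_{\mathcal O}xg\,dx$, integration by parts and (2) give
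$$dY=-\frac1{2\pi i}\oint_{\mathcal O}(ag^2+bg+q)\,dx\,dt+d\mathcal M^{\mathcal O},\qquad d\langle\mathcal M^{\mathcal O}\rangle=2\nu(\operatorname{int}\mathcal O)\,dt.\tag{13}$$
Circles with disjoint interiors give orthogonal martingales.

**(b)** Let $\mathcal O$ enclose a single particle $\xi_i$ and neither $0$ nor $1$. Then $Y=\varepsilon_i\xi_i$. Write $g=\varepsilon_i/(x-\xi_i)+g_i$. The residue in (13) is $(a'+2\varepsilon_iag_i+\varepsilon_ib)(\xi_i)$. By (a), $g_i(\xi_i)=\sum_{j\ne i}\varepsilon_j/(\xi_i-\xi_j)$ at almost all times. This proves the stated equation as long as $\xi_i\in\mathfrak X$ has not collided.

Now take a circle with rational centre and radius whose closed disc avoids $0$ and $1$, and start at a rational time $t_0>0$. By (B4) and Theorem 2, the finitely many particles inside are distinct at time $t_0$. They all have the same charge. In the coordinate $y=\int|a(\xi)|^{-1/2}d\xi$, they satisfy
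$$dy_i=\sqrt2\,dB_i+\sum_{j\ne i}\frac{2\,dt}{y_i-y_j}+O(1)\,dt$$
up to the stopping time or the first collision. This is Dyson's Brownian motion with $\beta=2$, plus a bounded drift. By Girsanov's theorem there is no collision.

By continuity of paths, any collision in $\mathfrak X$ at a positive time would occur in one of countably many such windows. So none occurs. Normalizing the orthogonal martingales in (13), and using independent Brownian increments while $\xi_i\notin\mathfrak X$, gives the $B_i$ by Lévy's theorem.

**(c)** Let $\mathcal O$ have centre $0$ and radius less than $1$. Then
$$Y=\gamma^++\sum_{\xi_i\in\operatorname{int}\mathcal O}|\xi_i| .$$
So a collapse occurs exactly when $Y=0$ for some small rational radius. The quantity $\nu(\operatorname{int}\mathcal O)$ is comparable to $Y$ and equals $Y(1+O(Y))$.

On $\mathcal O$ we have $g=-k/x+g_0+O(Y)$. Here $g_0$ is bounded and holomorphic inside $\mathcal O$, and the integer $k$ is constant up to the stopping time. Computing the residue at $0$ in (13) gives
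$$dY=\big((z-k)(z'-k)+O(Y)\big)dt+\sqrt{2Y(1+O(Y))}\,dB .$$
Make a time change with rate bounded above and below, and then a Girsanov change with bounded drift $O(\sqrt Y)$. Then $2Y$ becomes a stopped squared Bessel process of dimension $2(z-k)(z'-k)>0$. Such a process spends zero time at $0$, and it visits $0$ at positive times only if its dimension is less than $2$. Covering by countably many windows proves everything except unboundedness.

Suppose $(z-k)(z'-k)<1$. Let $\omega_*$ be the point with $\Phi=u^k$, and take radius $\frac12$. Then $Y(\omega_*)=0$. Fix a compact neighbourhood of $\omega_*$ on which no particle is near $\mathcal O$ and the integer above is $k$. By the Feller property there is $\tau>0$ such that, from all points close enough to $\omega_*$, the process leaves this neighbourhood before time $\tau$ with probability at most $\frac14$.

As $Y_0\to0$, the Bessel hitting time of $0$ tends to zero in probability, while the Girsanov densities stay bounded in $L^2$. So there is a neighbourhood $\mathcal U$ of $\omega_*$ from which a collapse occurs with probability at least $\frac12$.

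By Theorem 2(c), $P_t(\omega,\mathcal U)\to M(\mathcal U)>0$. Hence, from every $\omega$, the collapse times are unbounded with probability at least $M(\mathcal U)/2$. By the Markov property and Lévy's zero–one law, this probability is $1$. The symmetry $x\mapsto1-x$ gives the statement at $1$. ∎

## 6. Exponential moments

Theorem 3 requires all moments of $F(x)/F(y)$. Put
$$\mathcal N(\omega)=\sum_\pm\Big(\gamma^\pm+\sum_n\beta_n^\pm+\sum_n\log(1+\alpha_n^\pm)\Big).$$

**Lemma 5.** *For all $\omega$ and all $c,\tau>0$, we have $\mathbb E_\omega\sup_{t\le\tau}e^{c\mathcal N(X_t)}<\infty$.*

*Proof.* Let $x_0=(1+i)/2$, which corresponds to $u=i$, and put $\mu=|m(x_0)|$. By (2), $\Im m\ge0$ in the upper half-plane. By the Schwarz–Pick lemma, $|m|\asymp\mu$ on each compact subset of $\mathbb C\setminus\mathbb R$, uniformly in $\omega$. Derivatives and divided differences of $m$ are therefore $O(\mu)$ there.

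Fix a small $\epsilon>0$. For $0\le s\le\pi$, put
$$\zeta(s)=\epsilon(e^{is}+i/10),\qquad f(s)=-\log\Phi(e^{\zeta(s)}),\qquad f_1=\Re f .$$
Since $m=u\Phi'/\Phi$, we have $f'=-i\epsilon e^{is}m$. Thus $|f'|\asymp\mu$ and $|f''|\le C\mu$. Moreover $f_1'(0)\ge0\ge f_1'(\pi)$, because $\Im m\ge0$.

As $1/a=4\sinh^2(\zeta/2)$, equation (1) shows that $f(s)$ has drift
$$\kappa f'^2+O(1+\mu),\qquad\kappa=\frac{4\sinh^2(\zeta/2)}{\epsilon^2e^{2is}} .$$
For small $\epsilon$ we have $\Re\kappa\ge\frac12$, and so $\Re(\kappa f'^2)\le-\frac14|f'|^2+Cf_1'^2$.

For $k\ge1$, let $U=\int_0^\pi e^{kf_1}ds$. The signs of $f_1'$ at the endpoints give
$$\int_0^\pi kf_1'^2e^{kf_1}ds\le-\int_0^\pi f_1''e^{kf_1}ds\le C\mu U .$$
By Itô's formula, the drift of $U$ is at most
$$\big(-2c_*k\mu^2+Ck^2(1+\mu)\big)U\le(-c_*k\mu^2+C_k)U,$$
where $c_*>0$ does not depend on $k$.

Next we show $U\ge\pi$. The function $-\log|\Phi(e^\zeta)|$ is subharmonic for $|\Im\zeta|<\pi$ and vanishes at $0$. It is even in $\Im\zeta$, and for $\Im\zeta>0$ its derivative in $\Im\zeta$ is $\Im m\ge0$. So its mean over our arc is at least its mean over the circle $|\zeta|=\epsilon$, which is nonnegative. Jensen's inequality gives $U\ge\pi$.

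The supermartingale inequality now gives
$$\mathbb E\exp\Big(c_*k\int_0^\tau\mu_t^2dt\Big)\le e^{C_k\tau}U(\omega)/\pi$$
for every $k$. In (1) at $x_0$, the drift is $O(1+\mu^2)$, and the brackets of the real and imaginary parts have density $O(\mu)$. Hence $\sup_{t\le\tau}|\log F_t(x_0)|$ has all exponential moments.

It remains to show $\mathcal N\le C|\log\Phi(i)|$. We have
$$|\Phi(i)|^{-2}=\prod_\pm e^{2\gamma^\pm}\prod_n\frac{1+2\alpha_n^\pm(1+\alpha_n^\pm)}{1-2\beta_n^\pm(1-\beta_n^\pm)} .$$
So the real part of $\log\Phi(i)$ controls every term of $\mathcal N$ except the $\beta$'s that exceed $\frac12$. Since $\beta_1^++\beta_1^-\le1$, these all belong to one family. They contribute to the imaginary part with a common sign, each by at least $\pi/4$ in absolute value. The remaining contributions to the imaginary part are controlled by the real part. ∎

The product formula gives $|F(x)|\le e^{C\mathcal N}$ on each closed substrip. It also gives $|1/F(y)|\le e^{C\mathcal N}$ on and outside each ellipse $\Im\theta=\text{const}>0$. On products of such sets,
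$$|G_\omega(x,y)|\le Ce^{C\mathcal N(\omega)}.\tag{14}$$
To see this, apply the maximum principle in $y$ outside whichever of two fixed smaller ellipses is farther from $x$.

## 7. Proof of Theorem 3

### 7.1 A dynamical Giambelli identity

The use of Giambelli identities to obtain determinantal processes comes from [BOS]. Complex Brownian motion appears in a related role in [KT13].

**Proposition 6.** *For all $d$, we have $\mathbb E_\omega\det[G_{X_t}(x_j,y_k)]_{j,k=1}^d=\det[\overline G_t(x_j,y_k)]_{j,k=1}^d$.*

*Proof.* Put $H=F(x)/F(y)$ and $\kappa=1/(y-x)$. By (1), $H$ has drift
$$(L_x+L'_y-\sigma)H-2m[x,y]H .$$
We have $a(x)\partial_xH=m(x)H$ and $a(y)\partial_yH=-m(y)H$. Since $a$ is quadratic and $b'=\sigma$, Leibniz's rule gives
$$(L_x+L'_y)(\kappa H)=\kappa\,(L_x+L'_y-\sigma)H-2\kappa\,m[x,y]H,\qquad(L_x+L_y')\kappa=R .$$
So $G=\kappa H-\kappa$ has drift $(L_x+L'_y)G+R$. By (1) and (2),
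$$d\langle G(x,y),G(x',y')\rangle=2\,\frac{F(x)F(x')}{F(y)F(y')}\int\frac{\nu(d\xi)}{(\xi-x)(\xi-x')(\xi-y)(\xi-y')}\,dt .$$
This is symmetric under $y\leftrightarrow y'$. The second derivatives of a determinant are antisymmetric under the same exchange. Therefore the Itô correction for $\det[G(x_j,y_k)]$ vanishes.

By Lemma 5, (14) and Cauchy's estimates, we may take expectations. The expected determinant $\Delta_d$ satisfies
$$\partial_t\Delta_d=\sum_j(L_{x_j}+L'_{y_j})\Delta_d+\sum_{j,k}(-1)^{j+k}R(x_j,y_k)\,\Delta_{d-1}(\widehat{x_j},\widehat{y_k}),$$
where hats denote omitted variables. This holds first at non-real points, and then everywhere by continuity. The function $\det[\overline G_t(x_j,y_k)]$ satisfies the same recursion with the same initial values. Bounded solutions on products of vertical and horizontal $\theta$-lines are unique, by the Feynman–Kac formula. Induction on $d$ finishes the proof. ∎

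### 7.2 Boundary values

**Lemma 7.** *Given $\delta,\tau>0$, there are $r,C>0$ with the following property. Let $\theta_1,\theta_2$ be at distance at least $\delta$ from $\pi\mathbb Z$, and let $J=[-\delta/2,\delta/2]$. Suppose*
$$\partial_tf=(L_x+L_y')f+cR\quad\text{on }[0,\tau]\times(\theta_1+iJ)\times(\theta_2+J),$$
*where $c$ is a constant. Then $f(\tau,\cdot)$ extends holomorphically to the polydisc of radius $r$ about $(\theta_1,\theta_2)$, and it is bounded there by $C(|c|+\sup|f|)$. The same holds for the homogeneous equations in one variable.*

*Proof.* In the real variables $s\in J^2$, this is the heat equation plus lower-order terms. The coefficients and the source are holomorphic and bounded in a complex neighbourhood, uniformly in $(\theta_1,\theta_2)$. So the lemma is the classical interior analyticity estimate. We recall the parameter trick [An], which shows the uniformity.

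By interior estimates, we may shrink the cylinder and assume that $f$ is smooth with controlled norms. Let $\chi$ be an interior cutoff with $\chi(0)=1$. For small real $\zeta\in\mathbb R^2$, the function $f(t,s+t\chi(s)\zeta)$ solves a linear parabolic Dirichlet problem. Its initial and boundary data do not depend on $\zeta$, and its coefficients and source are holomorphic in $\zeta$.

For complex $|\zeta|<r_0(\delta,\tau)$, this problem is a small perturbation of the problem at $\zeta=0$ in $W^{2,1}_p$, with $p$ large. A Neumann series gives a bounded solution that is holomorphic in $\zeta$. Evaluate it at $(\tau,0)$. ∎

Apply the lemma at base points within $r/2$ of the cuts. It shows that, for $t>0$, $\overline G_t$ continues analytically across the cuts from either side, in either or both variables. It also shows that $\mathsf r_\xi S_t\in\mathcal A$ and $\mathsf l_\xi S_t\in\mathcal A'$, continuously in $\xi\in\mathfrak X$. Applied to $T_\tau\mathsf r_\xi S_t$ and $T'_\tau\mathsf l_\xi S_t$, it shows that $K$ is well defined and continuous.

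### 7.3 Correlations from a fixed initial point

Let $0<t_1\le\dots\le t_n\le t$. Take $f\in C_c^\infty(\mathfrak X^n)$ whose support avoids $\xi_i=\xi_{i'}$ whenever $i\ne i'$ and $t_i=t_{i'}$. Let $Y=\sum f(\xi_1,\dots,\xi_n)$, where $\xi_i$ runs over the particles of $X_{t_i}$. A compact subset of $\mathfrak X$ contains $O(\mathcal N)$ particles, so $Y$ has all moments. We prove that, for every $d\ge0$ and every deterministic $d\times d$ matrix $(c_{jk})$,
$$\mathbb E\Big[Y\det[c_{jk}+G_{X_t}(x_j,y_k)]\Big]=\int f(\xi)\det\begin{bmatrix}K(t_i,\xi_i;t_{i'},\xi_{i'})&(T'_{t-t_i}\mathsf l_{\xi_i}S_{t_i})(y_k)\\(T_{t-t_{i'}}\mathsf r_{\xi_{i'}}S_{t_{i'}})(x_j)&c_{jk}+\overline G_t(x_j,y_k)\end{bmatrix}d\xi.\tag{15}$$
Both sides expand in the same way in minors of $(c_{jk})$. So it is enough to prove (15), for all $d$, with $c_{jk}=0$ or with $c_{jk}=1/(y_k-x_j)$. For $n=0$ it is Proposition 6. The general case follows by alternating two steps.

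*Increasing $t$ to $t+\tau$.* By the Markov property and Proposition 6, the conditional expectation of $\det[G_{X_{t+\tau}}]$, given the past at time $t$, is
$$\det\Big[T_\tau T'_\tau G_{X_t}+\int_0^\tau T_sT_s'R\,ds\Big].$$
Expand this in minors of the first term. Each is obtained from a minor of $G_{X_t}$ by applying $T_\tau$ to every $x$-variable and $T'_\tau$ to every $y$-variable. By (14) and Lemma 5, these operators commute with $\mathbb E[Y\,\cdot\,]$. On the right of (15), they act on individual rows and columns. Resumming gives (15) at time $t+\tau$.

*Adding particles at a time $t>t_n$.* Take all variables non-real and distinct. Adjoin rows and columns with $x=y=\zeta_i$, for $i=1,\dots,p$. Choose $c=0$ on the new diagonal entries and $c=1/(y-x)$ everywhere else.

On the left, factor $F(x)$ out of each row and $1/F(y)$ out of each column. The factors $F(\zeta_i)$ cancel. The remaining matrix has entries $-g_t(\zeta_i)$ on the new diagonal and $1/(y-x)$ elsewhere.

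Now take the distributional jump in each $\zeta_i$, at distinct points of $\mathfrak X$, with a minus sign outside $[0,1]$. The rational entries have no jump, and $[-g]=\sum\varepsilon_j\delta_{\xi_j}$. So the left determinant becomes the product of $p$ particle counting measures, times the original determinant with $c_{jk}=1/(y_k-x_j)$. We may pass to the limit under the expectation. Indeed, $|g(\zeta)|\le C\mathcal N/|\Im\zeta|$ near compact subsets of $\mathfrak X$, so the smeared expressions are bounded by $Ce^{C\mathcal N}$.

On the right, boundary values exist by §7.2. At a point of $(0,1)$, only the column variable depends on the side of approach. At a point outside $[0,1]$, only the row variable does. By multilinearity, the signed jump at $\xi$ applies $\mathsf l_\xi$ to the new row and $\mathsf r_\xi$ to the new column. This is (15) with the new particles included.

Taking $d=0$ in (15) identifies the correlation measures away from the equal-time diagonals. They do not charge those diagonals, by (B4) and Theorem 2(a). This proves Theorem 3 for a fixed initial point.

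### 7.4 Equilibrium

We first show that $T'_t$ is bounded, uniformly in $t$, in the supremum norm outside any fixed ellipse. It is compact for $t>0$, by parabolic smoothing on the ellipse. Moreover
$$L'y^{-n-1}=-E_ny^{-n-1}+O(y^{-n-2}).$$
So the coefficient of $y^{-1}$ is conserved. On the invariant hyperplane where it vanishes, every eigenvalue of the generator is at most $-E_1<0$. By compactness, $T_t'$ decays exponentially on this hyperplane, which gives the uniform bound.

On the line $\Re x=\frac12$ we have $T_t=e^{-th_1}$, by uniqueness of bounded solutions. The functions $G_\omega(\cdot,y)$ and $R(\cdot,y)$ are analytic on $|u|=1$ and vanish at $u=1$. So they belong to $\mathcal H_1$ and are orthogonal to $e_0$, with norms bounded for $y$ on an ellipse. The $\mathcal H_1$ norm dominates a multiple of the supremum norm on the circle. By (4),
$$T_tT'_tG_\omega=O(e^{-\lambda_*t}),\qquad T_tT_t'R=O(e^{-\lambda_*t})$$
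on the product of this line with any ellipse. Finitely many applications of Lemma 7 extend these bounds to any closed substrip. Hence $\overline G_\infty$ exists and $\overline G_t\to\overline G_\infty$.

By Lemma 7 again, $K(\tau+s,\cdot\,;\tau+t,\cdot)$ converges locally uniformly, as $\tau\to\infty$, to the kernel built from $S_\infty$. By Theorem 2(c), the law of $(X_{\tau+t_i})_i$ converges in total variation to its equilibrium counterpart. The correlation functions of each order are locally bounded, uniformly for large $\tau$, which gives uniform integrability of the particle counts. So the correlation functions pass to the limit. ∎
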